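\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6.5in,8.8in}]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}

\title{Extreme eigenvalues of log-concave ensembles without independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

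\begin{document}

\begin{abstract}
We study random matrices whose entries have a jointly log-concave law, with no independence or symmetry of any kind. For an isotropic log-concave $M\times N$ data matrix with $M\le N$, we prove that all eigenvalues of the sample covariance matrix are within $C\sqrt{M/N}$ of $1$. This is the optimal estimate, known so far for independent samples. For every variance profile, we show that independent exponential entries maximize the expected operator norm among all such matrices, up to a universal factor. For an arbitrary covariance structure, we obtain the norm bound that intrinsic freeness gives for Gaussian matrices, again up to a universal factor. The proofs use only a Poincar\'e inequality, which the recent solution of the KLS conjecture supplies. In particular, a Poincar\'e inequality alone forces a centered $n\times n$ random matrix to have norm $O(\sqrt n)$, with no logarithmic loss.
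\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background and matrix model}
Let $Y=(q_1,\dots,q_N)$ be a real $M\times N$ random matrix, regarded as a single random vector in $\R^{MN}$. A random vector is \emph{isotropic log-concave} if it has mean zero, identity covariance, and a density $e^{-V}$ with $V$ convex. Affine images of such vectors are called log-concave. We are interested in the eigenvalues $\lambda_1(S)\ge\dots\ge\lambda_M(S)$ of
\[
S:=\frac1N\sum_{i=1}^Nq_iq_i^*=\frac1NYY^*.
\]

The classical case is that of independent columns. Kannan, Lov\'asz and Simonovits \cite{KLS} asked how large $N$ must be for $S$ to be close to the identity. After the work of Bourgain \cite{Bou}, Rudelson \cite{Rud} and others, this was settled by Adamczak, Litvak, Pajor and Tomczak-Jaegermann \cite{ALPT1,ALPT2}. For $M\le N$ they proved that
\begin{equation}\label{alpt}
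1-C\sqrt{M/N}\le\lambda_M(S)\le\lambda_1(S)\le1+C\sqrt{M/N}
\end{equation}
with probability at least $1-2e^{-c\sqrt M}$. The Marchenko--Pastur law and the limits of the extreme eigenvalues were established in \cite{PP,CT}. Bao and Xu \cite{BX} proved spectral rigidity and, for unconditional columns, the Tracy--Widom law. Chen and Lyu \cite{CL} have removed the unconditionality; see \cite{FMPW,MM} for the underlying local laws. Independence of the columns is essential in all of these arguments.

Geometry offers many log-concave matrices without any independence, such as a uniform point in a polytope or a spectrahedron of matrices. For this class even the order of magnitude of the norm has, to our knowledge, remained open. A union bound over a net fails, because the tail of $\langle x,Yy\rangle$ may be only exponential. The matrix Poincar\'e inequalities of \cite{ABY,HT} lose a factor $\log n$ for $n\times n$ matrices. A comparison with Gaussian vectors that is valid for all norms, as in \cite{EL}, must lose at least $\sqrt{\log n}$. Sharp bounds are available when $Y$ is unconditional, by comparison with independent exponentials \cite{Lat,ALLPT}. For lower bounds on the smallest singular value, see \cite{FLM}.

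The gap is wider for matrices with inhomogeneous entries. For independent Gaussian entries the norm is known up to constants \cite{BvH,LvHY}. For correlated Gaussian matrices and for sums of independent matrices, the theory of intrinsic freeness \cite{BBvH,BrvH} removes the logarithm from the leading term. Strzelecka \cite{Str} treated variance profiles with independent log-concave rows, up to logarithmic factors.

Here we prove bounds of all three kinds for general log-concave matrices.

\subsection{Main results}
The first two theorems are proved under the following hypothesis.

\begin{assumption}\label{ass}
The $M\times N$ matrix $Y$ is isotropic log-concave as a vector in $\R^{MN}$. The dimensions $M$ and $N$ are arbitrary.
\end{assumption}

The samples $q_i$ are then uncorrelated, but they need not be independent or identically distributed. Below, $C$ and $c$ are positive universal constants.

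\begin{thm}[Sample covariance matrices]\label{thm.cov}
Under Assumption \ref{ass}, for every $t\ge0$, with probability at least $1-2e^{-t}$,
\[
\|S-I\|\le C\Big(\frac{\sqrt M+t}{\sqrt N}+\frac{(\sqrt M+t)^2}{N}\Big).
\]
In particular, if $M\le N$, then \eqref{alpt} holds with probability at least $1-2e^{-\sqrt M}$.
\end{thm}

The rate $\sqrt{M/N}$ is attained by Gaussian matrices. The next theorem finds the largest possible norm for each variance profile.

\begin{thm}[Exponential entries are extremal]\label{thm.profile}
Let $Y$ satisfy Assumption \ref{ass}. Let $(a_{jk})$ be a deterministic real $M\times N$ matrix, and let $a_1^*\ge a_2^*\ge\cdots$ be the decreasing rearrangement of the numbers $|a_{jk}|$. Then
\begin{equation}\label{profile}
\E\|(a_{jk}Y_{jk})\|\le C\Big(\max_j\Big(\sum_ka_{jk}^2\Big)^{1/2}+\max_k\Big(\sum_ja_{jk}^2\Big)^{1/2}+\max_{r\ge1}a_r^*\log(r+1)\Big).
\end{equation}
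If the $Y_{jk}$ are independent symmetric exponential variables, the reverse inequality holds with another universal constant.
\end{thm}

Our last theorem allows arbitrary correlations and does not require log-concavity. Let $\bH_n$ be the space of $n\times n$ Hermitian matrices.

\begin{defin}[Poincar\'e ensemble]\label{def.P}
A centered, square integrable random matrix $H\in\bH_n$ is a Poincar\'e ensemble with directions $A_1,\dots,A_m\in\bH_n$ if
\begin{equation}\label{P}
\Var F(H)\le\sum_{a=1}^m\E|\partial_aF(H)|^2,\qquad \partial_aF(H):=\frac{\mathrm d}{\mathrm dt}F(H+tA_a)\Big|_{t=0},
\end{equation}
for all $C^1$ functions $F:\bH_n\to\R$ with bounded gradient. Its parameters are
\[
\sigma^2:=\Big\|\sum_aA_a^2\Big\|,\qquad v^2:=\big\|(\Tr A_aA_b)_{a,b=1}^m\big\|.
\]
\end{defin}

\begin{thm}[Norm of a Poincar\'e ensemble]\label{thm.main}
Every Poincar\'e ensemble satisfies
\[
\E\|H\|\le3\sigma+Cv\log^{3/2}(2n),\qquad 
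\bP\big(\|H\|>3\sigma+Cv(\log^{3/2}(2n)+t)\big)\le e^{-t}\quad(t\ge0).
\]
\end{thm}

The bound of \cite{ABY,HT} in this setting is $C\sigma\log(2n)$. For Gaussian matrices, \cite{BBvH} gives the bound of Theorem \ref{thm.main} with any constant larger than $2$ in place of $3$. Thus the Gaussian estimate survives under a Poincar\'e inequality alone.

\begin{corollary}\label{cor}
(i) Let $H\in\bH_n$ be centered and log-concave, and let $\Cov H$ be its covariance operator on $(\bH_n,\|\cdot\|_{\HS})$. Then
\[
c\|\E H^2\|^{1/2}\le\E\|H\|\le C\big(\|\E H^2\|^{1/2}+\|\Cov H\|^{1/2}\log^{3/2}(2n)\big).
\]
(ii) Let $\xi\in\R^m$ be isotropic log-concave and let $\Psi:\R^m\to(\bH_n,\|\cdot\|_{\HS})$ be $K$-Lipschitz. Then
\[
\bP\big(\|\Psi(\xi)-\E\Psi(\xi)\|>CK(\sqrt n+t)\big)\le e^{-t}\qquad(t\ge0).
\]
In particular, $\E\|Y\|\le C(\sqrt M+\sqrt N)$ under Assumption \ref{ass}.
\end{corollary}

\begin{remark}\upshape
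We prove no limit law, and no universal one exists in this generality. If $g$ is an $n\times(n+1)$ standard Gaussian matrix, then $gg^*$ has density proportional to $e^{-\frac12\Tr(\cdot)}$ on the positive cone, so it is log-concave. Its centered version $H$ has the covariance of a GOE matrix, but $\|H\|/\|\E H^2\|^{1/2}$ tends to $3$ rather than $2$. The uniform measure on the operator norm ball is a Jacobi ensemble, which has a hard edge and no Tracy--Widom fluctuations.
\end{remark}

\begin{remark}\upshape
We do not know whether the exponent $3/2$ in Theorem \ref{thm.main} can be lowered to $1$. Diagonal matrices with exponential entries show that it cannot be smaller than $1$, and Theorem \ref{thm.profile} reaches $1$ for variance profiles. The statements about log-concave matrices rely on the recent solution of the KLS conjecture (Theorem \ref{thm.KLS}). Theorem \ref{thm.main} does not.
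\end{remark}

\subsection{Proof strategy}
Let $G=(H-z)^{-1}$ be the Green function. Applying a Poincar\'e inequality to $G$ is a classical way to show that the fluctuation terms in a self-consistent equation are negligible \cite{HTh,PS}. In our setting there is no such equation, since the covariance does not determine the spectral distribution. We use the Poincar\'e inequality to obtain the leading term instead. With $\cS[B]=\sum_aA_aBA_a$, it reads
\[
\E\,G^*G\preceq(\E G)^*(\E G)+\E\,G^*\cS[G^*G]G .
\]
We show that $\cS[G^*G]$ concentrates in operator norm as soon as $\Im z\ge Cv\sqrt{\log n}$. The display then becomes a quadratic inequality for $\|\E G^*G\|$, and a continuity argument bounds this quantity for $|z|\ge3\sigma$. The concentration step rests on a variance estimate that is close in spirit to the bound on crossings in \cite{BBvH}.

The second step turns this bound into the absence of outliers. We apply \eqref{P} to a truncated exponential of $H$, as in \cite{ABY,HT}. Those papers bound all divided differences by the derivative, which causes the logarithmic loss. We keep their decay in the distance between eigenvalues, and control the resulting sum by $\cS[G^*G]$.

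For Theorem \ref{thm.profile} we add three steps of a De Giorgi type iteration, which give the optimal logarithm. The dimension is then removed by a decomposition into layers, following \cite{LvHY}.

\subsection{Notations and conventions}
We write $|x|$ for the Euclidean norm, and $\|A\|$, $\|A\|_{\HS}$ for the operator and Hilbert--Schmidt norms. The semidefinite order is $\preceq$. The divided difference of $f$ is $f[x,y]=(f(x)-f(y))/(x-y)$, with $f[x,x]=f'(x)$. Spectral projections are written as $\mathbf 1(|H|>x)$. The constants $C,c$ may change from line to line.

\subsection{Organization}
Section \ref{sec.pre} gathers the tools, including a criterion for the absence of outliers. The Green function estimate is in Section \ref{sec.green}. In Section \ref{sec.main} we deduce Theorem \ref{thm.main}, Corollary \ref{cor} and Theorem \ref{thm.cov}. Sections \ref{sec.profile} and \ref{sec.tech} contain the proof of Theorem \ref{thm.profile}.

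\section{Preliminaries}\label{sec.pre}

Log-concavity enters the upper bounds only through the following result, see \cite[Theorem 1.1]{BKL} and the concurrent works \cite{BK,SZ}.

\begin{thm}[KLS inequality]\label{thm.KLS}
There is a universal constant $C_{\rm KLS}$ such that
\[
\Var F(\xi)\le C_{\rm KLS}\,\E|\nabla F(\xi)|^2
\]
for every $m$, every isotropic log-concave $\xi\in\R^m$ and every locally Lipschitz $F:\R^m\to\R$.
\end{thm}

Now let $H$ be a Poincar\'e ensemble and put $\cS[B]:=\sum_aA_aBA_a$. This map preserves the semidefinite order, and $\|\cS[B]\|\le\sigma^2\|B\|$ for $B\succeq0$. For every complex matrix $B$ and all complex numbers $c_a$,
\begin{equation}\label{v}
\sum_a|\Tr A_aB|^2\le v^2\|B\|_{\HS}^2,\qquad \Big\|\sum_ac_aA_a\Big\|_{\HS}^2\le v^2\sum_a|c_a|^2 .
\end{equation}
Taking $B=xy^*$ and summing over $y$ in an orthonormal basis gives $\sigma^2\le nv^2$.

The proofs use $\sigma$ and $v$ only through these inequalities. Hence both may be replaced by larger numbers, as long as $\sigma^2\le nv^2$. After padding $H$ with zeros, we assume that $n$ exceeds a large universal constant, and we write
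\[
\ell:=\log n .
\]

By summing over real coordinates, \eqref{P} extends to vector-valued and matrix-valued functions. For $F(H)=Hx$ it gives
\begin{equation}\label{second}
\|\E H^2\|\le\sigma^2 .
\end{equation}
If $F$ is smooth and $K$-Lipschitz in the Hilbert--Schmidt norm, then $\sum_a|\partial_aF|^2\le v^2K^2$ by \eqref{v}. The exponential concentration theorem of Gromov and Milman \cite{GM} therefore gives
\begin{equation}\label{GM}
\bP\big(|F(H)-\E F(H)|>CvKt\big)\le2e^{-t}\qquad(t\ge0).
\end{equation}
By mollification this holds for every $K$-Lipschitz $F$.

We also recall the Daleckii--Krein formula. If $Z=\sum_iz_iw_iw_i^*$ is a spectral decomposition and $f\in C^1$, the derivative of $f(Z)$ in a direction $B$ has entries $f[z_i,z_j]\,w_i^*Bw_j$ in the basis $(w_i)$. In particular, $Z\mapsto f(Z)$ has the same Lipschitz constant in the Hilbert--Schmidt norm as $f$.

\begin{lemma}\label{lem.proj}
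Let $P$ be a random orthogonal projection, and let $W$ be a random matrix or vector with $PW=W$. Then $\|\E W\|_{\HS}^2\le\|\E P\|\,\E\|W\|_{\HS}^2$.
\end{lemma}

\begin{proof}
For deterministic $B$ we have $|\E\Tr B^*W|^2=|\E\Tr(PB)^*W|^2\le\Tr(B^*(\E P)B)\,\E\|W\|_{\HS}^2$. Take $B=\E W$.
\end{proof}

The next lemma will be used three times. Let $Z=Z(H)\in\bH_n$ be a $C^1$ function of $H$ with bounded derivative and $\E Z=0$. Denote its eigenvalues by $z_i$ and its orthonormal eigenvectors by $w_i$. Set
\[
\Gamma:=\sum_a(\partial_aZ)^2,\qquad s_{ij}:=\sum_a|w_i^*(\partial_aZ)w_j|^2 .
\]
Then $s_{ij}=s_{ji}$ and $\sum_js_{ij}=w_i^*\Gamma w_i$.

\begin{lemma}[Criterion for the absence of outliers]\label{lem.crit}
Let $\theta>0$ and $0<L\le\Lambda$. Suppose that $\|\E Z^2\|\le L^2/9$ and that $\theta^2\|\Gamma\|\le n$ almost surely. Suppose also that, outside an event of probability $p$,
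\begin{equation}\label{crit}
\sum_{j:\ z_j\le\min\{z_i,\ \Lambda+1/\theta\}}s_{ij}\,\min\Big\{\theta,\frac1{z_i-z_j}\Big\}^2\le\frac25\qquad\text{for all $i$ with $z_i>L$}.
\end{equation}
Then $\bP(\max_iz_i>\Lambda)\le Cn^2\big(e^{-2\theta(\Lambda-L)}+p\big)$.
\end{lemma}

\begin{proof}
Define $f(x)=e^{\theta(x-\Lambda)}$ for $x\le\Lambda$. Let $f'$ decrease linearly from $\theta$ to $0$ on $[\Lambda,\Lambda+1/\theta]$, and let $f$ be constant afterwards. Then $f\in C^1$, $0<f\le3/2$ and $0\le f'\le\theta f$. Hence, for $x\ge y$,
\[
0\le f[x,y]\le f(x)\min\Big\{\theta,\frac1{x-y}\Big\}\mathbf 1(y\le\Lambda+1/\theta).
\]
Put $\mu:=\E\Tr f(Z)^2$. By \eqref{P} and the symmetry of $s_{ij}$,
\begin{equation}\label{crit1}
\mu\le\|\E f(Z)\|_{\HS}^2+2\,\E\sum_i\sum_{j:\,z_j\le z_i}s_{ij}f[z_i,z_j]^2 .
\end{equation}
The inner sum is always at most $\theta^2\|\Gamma\|f(z_i)^2\le nf(z_i)^2$. We use this bound when $z_i\le L$ and on the exceptional event, and we use \eqref{crit} otherwise. So the last term of \eqref{crit1} is at most
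\[
\tfrac45\mu+2n^2f(L)^2+5n^2p .
\]

Let $P=\mathbf 1(Z>L)$. Since $P\preceq Z^2/L^2$, we have $\|\E P\|\le1/9$. Split $f(Z)=Pf(Z)+(I-P)f(Z)$ and apply Lemma \ref{lem.proj} to the first part. This gives
\[
\|\E f(Z)\|_{\HS}^2\le\big(\tfrac13\sqrt\mu+\sqrt n\,f(L)\big)^2\le\tfrac16\mu+3nf(L)^2 .
\]
As $\frac45+\frac16<1$, we conclude that $\mu\le Cn^2(f(L)^2+p)$. Finally, $f(\Lambda)=1$ implies $\bP(\max_iz_i>\Lambda)\le\mu$.
\end{proof}

\section{Green function estimate}\label{sec.green}

For $z=E+\ii\eta$ with $\eta>0$, define
\[
G\equiv G(z):=(H-z)^{-1},\qquad \cM\equiv\cM(z):=\cS[G^*G].
\]
Let $C_0\ge1$ be a large universal constant, to be chosen in Lemma \ref{lem.LD}, and set
\[
\eta_0:=C_0v\sqrt\ell,\qquad D:=\{z\in\mathbb C:\ |z|\ge3\sigma,\ \Im z\ge\eta_0\}.
\]
For $\eta\ge\eta_0$ we have the deterministic bound $\|\cM\|\le\sigma^2/\eta^2\le n$. All the main results rest on the following estimate.

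\begin{thm}[Green function estimate]\label{thm.green}
For every $z\in D$,
\[
\sigma^2\|\E\,G^*G\|<\frac13\qquad\text{and}\qquad\bP\Big(\|\cM\|>\frac13+\frac1{100}\Big)\le n^{-20}.
\]
\end{thm}

We derive it from a concentration estimate for $\cM$.

\begin{lemma}[Large deviation lemma]\label{lem.LD}
If $C_0$ is large enough, $\eta\ge\eta_0$ and $\|\E\cM\|\le1$, then
\[
\bP\big(\|\cM\|>\|\E\cM\|+\tfrac1{100}\big)\le n^{-20}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm.green}]
Put $s(z):=\sigma^2\|\E G^*G\|$, so that $\|\E\cM\|\le s(z)$. By Lemma \ref{lem.LD}, the second claim follows from the first. The function $s$ is continuous and tends to $0$ as $\eta\to\infty$. With each of its points, $D$ contains the vertical ray above that point. It therefore suffices to show that $s(z)\ne1/3$ on $D$.

Suppose that $s(z)=1/3$ for some $z\in D$. Fix a unit vector $x$ and let
\[
\Delta:=\sigma^2\,\E|(G-\E G)x|^2 .
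\]
Since $\partial_aG=-GA_aG$, inequality \eqref{P} and Lemma \ref{lem.LD} give
\[
\Delta\le\sigma^2\,\E\sum_a|GA_aGx|^2=\sigma^2\,\E\langle Gx,\cM Gx\rangle\le\Big(\frac13+\frac1{100}\Big)\frac13+n^{-20}\frac{\sigma^4}{\eta^4}\le0.115 .
\]

Next we bound the mean. From $zG=HG-I$ and $\E H=0$ we get
\[
z\,\E Gx=\E[H(G-\E G)x]-x .
\]
For every unit vector $y$, Cauchy--Schwarz and \eqref{second} give $|\E\langle Hy,(G-\E G)x\rangle|\le\sqrt\Delta\le0.34$. Since $|z|\ge3\sigma$, it follows that $\sigma|\E Gx|\le1.34/3$. Therefore
\[
\sigma^2\,\E|Gx|^2=\sigma^2|\E Gx|^2+\Delta\le0.2+0.115<\frac13 .
\]
Taking the supremum over $x$ contradicts $s(z)=1/3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.LD}]
We first claim that, for all matrices $B_1,B_2$ and all vectors $x$,
\begin{equation}\label{cross}
\sum_b\big|\cS[B_1A_bB_2]x\big|^2\le v^4\|B_1\|^2\,\langle x,\cS[B_2^*B_2]x\rangle .
\end{equation}
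Let $y$ run over an orthonormal basis. We have $y^*\cS[B_1A_bB_2]x=\Tr\big(A_bB_2\cS[xy^*]B_1\big)$. By the first inequality in \eqref{v}, the left side of \eqref{cross} is at most
\[
v^2\|B_1\|^2\sum_y\|B_2\cS[xy^*]\|_{\HS}^2 .
\]
The $k$-th row of $B_2\cS[xy^*]$ is $y^*\sum_ac_{ka}A_a$, where $c_{ka}=(B_2A_ax)_k$. By the second inequality in \eqref{v},
\[
\sum_y\|B_2\cS[xy^*]\|_{\HS}^2=\sum_k\Big\|\sum_ac_{ka}A_a\Big\|_{\HS}^2\le v^2\sum_a|B_2A_ax|^2 .
\]
This proves \eqref{cross}.

Now let $Z=\cM-\E\cM$. Then
\[
\partial_bZ=-\cS[G^*A_bG^*G]-\cS[G^*GA_bG].
\]
Apply \eqref{cross} with $(B_1,B_2)=(G^*,G^*G)$ and with $(B_1,B_2)=(G^*G,G)$. Since $\|G\|\le1/\eta_0$, we obtain
\begin{equation}\label{self}
\Gamma\preceq K\cM\preceq K(I+Z),\qquad K:=\frac{4v^4}{\eta_0^4}=\frac4{C_0^4\ell^2}.
\end{equation}
Inequality \eqref{P}, applied to the vectors $Zx$, then gives $\|\E Z^2\|\le\|\E\Gamma\|\le K$.

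We use Lemma \ref{lem.crit} with
\[
L=3\sqrt K,\qquad\theta=\frac1{3\sqrt K}=\frac{C_0^2\ell}{6},\qquad\Lambda=\frac1{100}.
\]
For large $C_0$ we have $\Lambda\ge2L$, $\theta\ge1$ and $\Lambda+1/\theta\le1$. Also $\theta^2\|\Gamma\|\le\|\cM\|\le n$. In \eqref{crit} every index $j$ has $z_j\le1$. So, by \eqref{self}, the left side of \eqref{crit} is at most
\[
K(1+z_i)\min\Big\{\theta,\frac1{(z_i-1)_+}\Big\}^2\le3K\theta^2=\frac13 ,
\]
as one sees by treating $z_i\le2$ and $z_i>2$ separately. Thus the lemma applies with $p=0$, and
\[
\bP\big(\max_iz_i>\tfrac1{100}\big)\le Cn^2e^{-\theta/100}\le n^{-20}
\]
when $C_0$ is large. Since $\cM\succeq0$, we have $\|\cM\|\le\|\E\cM\|+\max_iz_i$, which finishes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm.main} and \ref{thm.cov}}\label{sec.main}

\begin{proof}[Proof of Theorem \ref{thm.main}]
We apply Lemma \ref{lem.crit} to $Z=H$, with
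\[
L=3\sigma,\qquad\theta=\frac1{4\eta_0},\qquad\Lambda=3\sigma+20\eta_0\ell .
\]
The first two hypotheses follow from \eqref{second} and $\theta^2\sigma^2\le n$.

If $|E-E'|\le\eta_0/100$, then $\cM(E+\ii\eta_0)\preceq1.01^2\,\cM(E'+\ii\eta_0)$. Apply Theorem \ref{thm.green} on a grid of $O(\ell)$ points. Outside an event of probability $n^{-19}$, we get
\begin{equation}\label{unif}
\|\cM(E+\ii\eta_0)\|\le0.36\qquad\text{for all }E\in[L,\Lambda+1/\theta].
\end{equation}

Let $z_i>L$ be an eigenvalue of $H$ and put $E=\min\{z_i,\Lambda+1/\theta\}$. For $z_j\le E$,
\[
\min\Big\{\theta,\frac1{z_i-z_j}\Big\}^2\le\min\Big\{\theta,\frac1{E-z_j}\Big\}^2\le\frac{1+\theta^2\eta_0^2}{(E-z_j)^2+\eta_0^2}.
\]
Moreover,
\[
\sum_j\frac{s_{ij}}{(E-z_j)^2+\eta_0^2}=\sum_a|G(E+\ii\eta_0)A_aw_i|^2=w_i^*\cM(E+\ii\eta_0)w_i .
\]
So, on the event \eqref{unif}, the left side of \eqref{crit} is at most $\frac{17}{16}\cdot0.36<\frac25$. Lemma \ref{lem.crit} gives $\bP(\lambda_1(H)>\Lambda)\le Cn^{-8}$.

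The same holds for $-H$, so the median of $\|H\|$ is at most $\Lambda=3\sigma+20C_0v\ell^{3/2}$. Both claims now follow from \eqref{GM}, applied to the $1$-Lipschitz function $\|H\|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Write $H=\sum_a\xi_aB_a$ with $\xi$ isotropic log-concave. By Theorem \ref{thm.KLS}, $H$ is a Poincar\'e ensemble with directions $\sqrt{C_{\rm KLS}}B_a$. Its parameters are
\[
\sigma^2=C_{\rm KLS}\|\E H^2\|,\qquad v^2=C_{\rm KLS}\|\Cov H\|.
\]
This gives the upper bound. The lower bound follows from $\E\|H\|^2\ge\|\E H^2\|$ and the equivalence of the first two moments of a norm of a log-concave vector (Borell's lemma).

(ii) For $F\in C^1$ we have $|\nabla(F\circ\Psi)|\le K|(\nabla F)\circ\Psi|$ almost everywhere. Hence $\Psi(\xi)-\E\Psi(\xi)$ is a Poincar\'e ensemble, whose directions are $K\sqrt{C_{\rm KLS}}$ times an orthonormal basis of $\bH_n$. Here $v^2=C_{\rm KLS}K^2$ and $\sigma^2=nv^2$, and Theorem \ref{thm.main} gives the claim. For the last assertion, take
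\begin{equation}\label{dilation}
\Psi(Y)=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},
\end{equation}
which is $\sqrt2$-Lipschitz and has norm $\|Y\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cov}]
Let $R=C_1(\sqrt{M+N}+t)$. By Corollary \ref{cor}(ii) and \eqref{dilation}, the universal constant $C_1$ can be chosen so that
\[
\bP(\|Y\|>R)\le e^{-t},\qquad\E\|Y\|^2\mathbf 1(\|Y\|>R)\le C .
\]
Let $\widetilde Y$ be the nearest point to $Y$, in the Hilbert--Schmidt norm, in the convex set $\{B:\|B\|\le R\}$. The map $Y\mapsto\widetilde Y$ is $1$-Lipschitz, so $Y\mapsto\widetilde Y\widetilde Y^*\in\bH_M$ is $2R$-Lipschitz. Applying Corollary \ref{cor}(ii) again, now with $n=M$, we get
\[
\|\widetilde Y\widetilde Y^*-\E\widetilde Y\widetilde Y^*\|\le CR(\sqrt M+t)
\]
with probability at least $1-e^{-t}$.

We also have $\|YY^*-\widetilde Y\widetilde Y^*\|\le\|Y\|^2\mathbf 1(\|Y\|>R)$ and $\E YY^*=NI$. Hence $\|\E\widetilde Y\widetilde Y^*-NI\|\le C$, and $\widetilde Y=Y$ with probability at least $1-e^{-t}$. Dividing by $N$ proves the first claim. The second is the case $t=\sqrt M$.
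\end{proof}

\section{Matrices with a variance profile}\label{sec.profile}

The lower bound in Theorem \ref{thm.profile} is elementary. The norm dominates the Euclidean norm of every row and column, whose first and second moments are comparable. It also dominates the $r$ entries with the largest coefficients, and the maximum of $r$ independent exponential variables has mean at least $c\log(r+1)$.

For the upper bound we pass to the symmetric matrix as in \eqref{dilation}, and rescale using Theorem \ref{thm.KLS}. It then suffices to consider
\begin{equation}\label{Hprofile}
H=\sum_{j<k}\xi_{jk}A_{jk},\qquad A_{jk}=b_{jk}(e_je_k^*+e_ke_j^*).
\end{equation}
Here $b_{jk}=b_{kj}\ge0$ and $b_{jj}=0$, and $\xi$ is a centered vector with $\Var F(\xi)\le\E|\nabla F(\xi)|^2$ for all locally Lipschitz $F$. This is a Poincar\'e ensemble with
\[
\sigma^2=\max_j\sum_kb_{jk}^2,\qquad v=\sqrt2\max_{j,k}b_{jk}.
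\]
Every principal submatrix of $H$ has the same form.

\subsection{The optimal logarithm}

\begin{prop}\label{prop.log}
The matrix \eqref{Hprofile} satisfies $\E\|H\|\le C(\sigma+v\log(2n))$.
\end{prop}

By increasing $\sigma$ or $v$, we may assume for this proof that
\begin{equation}\label{normal}
\sigma=v\ell .
\end{equation}
We measure the tail of the spectrum by
\[
\alpha(x):=\|\E\,\mathbf 1(|H|>x)\| .
\]
Two lemmas are needed, both under \eqref{normal}. They are proved in Section \ref{sec.tech}.

\begin{lemma}\label{lem.mass}
Let $f:\R\to[0,1]$ be a $C^1$ function with $|f'|\le1/\sigma$. With probability at least $1-n^{-20}$,
\[
\|\cS[f(H)^2]\|\le4\sigma^2\|\E f(H)^2\|+Cv^2 .
\]
In particular, for each $x\ge0$, with the same probability,
\begin{equation}\label{mass}
\|\cS[\mathbf 1(|H|>x+6\sigma)]\|\le4\sigma^2\alpha(x)+Cv^2 .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem.step}
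For $x\ge3\sigma$ we have $\alpha(x+18\sigma)\le C\big(\alpha(x)^2+\ell^{-2}\big)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop.log}]
For $|E|\ge3\sigma$ and $G=G(E+\ii\eta_0)$, Theorem \ref{thm.green} gives
\[
\|\E\,\mathbf 1(|H-E|\le\eta_0)\|\le2\eta_0^2\|\E G^*G\|\le\eta_0^2/\sigma^2 .
\]
Cover $\{3\sigma\le|E|\le T\sigma\}$ by $O(T\sigma/\eta_0)$ such intervals, and use \eqref{second} for the rest of the tail. Since $\eta_0/\sigma=C_0\ell^{-1/2}$, the choice $T=\ell^{1/6}$ gives
\[
\alpha(3\sigma)\le CT\ell^{-1/2}+T^{-2}\le C\ell^{-1/3}.
\]

Three applications of Lemma \ref{lem.step} improve the exponent to $2/3$, $4/3$ and finally $2$. Thus $\alpha(57\sigma)\le C\ell^{-2}$. By \eqref{mass} and \eqref{normal}, the projection $P=\mathbf 1(|H|>63\sigma)$ satisfies
\[
\|\cS[P]\|\le C_2v^2
\]
with probability at least $1-n^{-20}$, for a universal constant $C_2\ge1$.

Apply Lemma \ref{lem.crit} to $Z=H$, with $L=66\sigma$, $\theta=1/(2\sqrt{C_2}\,v)$ and $\Lambda=L+5\ell/\theta$. Let $z_i>L$. In \eqref{crit}, the indices $j$ with $|z_j|\le63\sigma$ contribute at most $\sigma^2/(3\sigma)^2=1/9$. On the above event, the others contribute at most $\theta^2w_i^*\cS[P]w_i\le1/4$. So \eqref{crit} holds, and $\bP(\lambda_1(H)>\Lambda)\le Cn^{-8}$. The same is true for $-H$. Since $\Lambda\le C\sigma$, the proposition follows from \eqref{GM}.
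\end{proof}

\subsection{Proof of Theorem \ref{thm.profile}}
We return to the original value of $\sigma$. Let $b_1^*\ge b_2^*\ge\cdots$ be the rearrangement of $(b_{jk})_{j<k}$, and put $\tau:=\max_rb_r^*\log(r+1)$. We must show that $\E\|H\|\le C(\sigma+\tau)$.

Set $n_1=2$, $n_{r+1}=n_r^7$ and $I_1=\emptyset$. We obtain $I_{r+1}\subset\{1,\dots,n\}$ by adding to $I_r$
\begin{itemize}
\item every $j$ such that $b_{jk}>\sigma/n_r^2$ for some $k\in I_r$;
\item both indices of each of the $n_r$ largest coefficients;
\item all indices $j\le n_r$.
\end{itemize}
Each row has at most $n_r^4$ coefficients larger than $\sigma/n_r^2$. By induction, $|I_{r+1}|\le n_r^5+4n_r\le n_{r+1}$. The layers $J_r:=I_r\setminus I_{r-1}$, $r\ge2$, form a partition of $\{1,\dots,n\}$. Write
\[
H=H_{\rm near}+R+R^*,\qquad R=\sum_{r\ge2}R_r .
\]
Here $H_{\rm near}$ keeps the blocks $J_r\times J_{r'}$ with $|r-r'|\le1$, and $R_r$ keeps the block $J_{r+2}\times I_r$.

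We first bound $H_{\rm near}$. Let $H_r$ be the principal submatrix of $H$ on $J_r\cup J_{r+1}$. Since $H_{\rm near}$ is block tridiagonal, $\|H_{\rm near}\|\le3\max_r\|H_r\|$. For $r\ge3$, the coefficients of $H_r$ are at most $\tau/\log n_{r-2}$, and its dimension is at most $n_{r+1}=n_{r-2}^{343}$. The matrix $H_2$ has bounded dimension and coefficients at most $\tau/\log2$. Proposition \ref{prop.log} therefore gives $\E\|H_r\|\le C(\sigma+\tau)$ for all $r$. The Poincar\'e inequality gives $\Var\|H_r\|\le C\tau^27^{-2r}$. Hence
\[
\E\max_r\|H_r\|\le\max_r\E\|H_r\|+\sum_r(\Var\|H_r\|)^{1/2}\le C(\sigma+\tau).
\]

We turn to $R$. The matrices $R_r$ occupy disjoint sets of rows, so $R^*R=\sum_rR_r^*R_r$. The Poincar\'e inequality for the vectors $Rx$ gives $\|\E R^*R\|\le\sigma^2$. Let $\rho_j$ be the $j$-th row of $R_r$, where $j\in J_{r+2}$. As $j\notin I_{r+1}$,
\[
\E|\rho_j|^2\le\sum_{k\in I_r}b_{jk}^2\le\sigma^2n_r^{-3}.
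\]
The derivative of $R_r^*R_r$ in the variable attached to the entry $(j,k)$ has Hilbert--Schmidt norm at most $2b_{jk}|\rho_j|$. One more application of the Poincar\'e inequality yields
\[
\E\|R_r^*R_r-\E R_r^*R_r\|_{\HS}^2\le4\sigma^2n_r^{-3}\sum_{k\in I_r}\sum_jb_{jk}^2\le4\sigma^4n_r^{-2}.
\]
Thus $\E\|R\|^2\le\sigma^2+2\sigma^2\sum_rn_r^{-1}\le C\sigma^2$, and the proof is complete. \qed

\section{Technical estimates in Section \ref{sec.profile}}\label{sec.tech}

\subsection{Proof of Lemma \ref{lem.mass}}
For $B\succeq0$ and any matrix $X$ we have $(X+X^*)B(X+X^*)\preceq2XBX^*+2X^*BX$. Taking $X=b_{jk}e_je_k^*$ and summing over $j<k$ gives
\[
\cS[B]\preceq2\diag\Big(\sum_kb_{jk}^2B_{kk}\Big)_{j=1}^n .
\]
Therefore
\[
\|\cS[f(H)^2]\|\le2\max_j\Xi_j^2,\qquad\Xi_j:=\big\|f(H)\diag(b_{j1},\dots,b_{jn})\big\|_{\HS}.
\]
Clearly $\E\Xi_j^2\le\sigma^2\|\E f(H)^2\|$. As a function of $H$, $\Xi_j$ is Lipschitz with constant at most $v/\sigma=1/\ell$. By \eqref{GM} with $t=22\ell$, we have $\Xi_j\le\E\Xi_j+Cv$ for all $j$, with probability at least $1-n^{-20}$. This proves the first claim. For \eqref{mass}, choose $f$ equal to $0$ on $[-x,x]$ and to $1$ outside $[-x-6\sigma,x+6\sigma]$. \qed

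\subsection{Proof of Lemma \ref{lem.step}}
Put $\delta=6\sigma$. Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$ and $|\chi'|\le2$. Define
\[
f(\lambda):=\chi\Big(\frac{|\lambda|-x-2\delta}{\delta}\Big),\qquad F:=f(H),\qquad P:=\mathbf 1(|H|>x+\delta),\qquad Q:=I-P .
\]
Let $\mu:=\|\E F^2\|$. Since $\alpha(x+3\delta)\le\mu$, it suffices to bound $\mu$.

Fix a unit vector $y$. We have $PF=F$ and $\|\E P\|\le1/9$ by \eqref{second}. So \eqref{P} and Lemma \ref{lem.proj} give
\begin{equation}\label{step0}
\E|Fy|^2\le\frac\mu9+\E\sum_a|(\partial_aF)y|^2 .
\end{equation}
The block $Q(\partial_aF)Q$ vanishes. We estimate the other three blocks.

The function $f'$ is a combination of two bumps of width $\delta$. Hence $f'(\lambda)=\int e^{\ii t\lambda}\omega(t)\,\mathrm dt$ with $\int|\omega|\le C/\delta$. By the Daleckii--Krein formula,
\[
P(\partial_aF)P=\int_{\R}\int_0^1e^{\ii stH}PA_aPe^{\ii(1-s)tH}\,\mathrm ds\ \omega(t)\,\mathrm dt .
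\]
Minkowski's inequality then gives
\begin{equation}\label{step1}
\sum_a|P(\partial_aF)Py|^2\le C\delta^{-2}\|\cS[P]\|\,|Py|^2 .
\end{equation}

If $f(\lambda)\ne0$ and $|\lambda'|\le x+\delta$, then $|\lambda|\ge x+2\delta$ and $f[\lambda,\lambda']=f(\lambda)\sum_{k\ge0}\lambda^{-k-1}\lambda'^k$. Thus
\[
P(\partial_aF)Q=\sum_{k\ge0}H^{-k-1}FA_aH^kQ ,
\]
where the negative powers act on the range of $F$. Note that $\sum_k(x+\delta)^k(x+2\delta)^{-k-1}=1/\delta$. Applying Minkowski's inequality to this series and to its adjoint, we obtain
\begin{equation}\label{step2}
\sum_a|P(\partial_aF)Qy|^2\le\delta^{-2}\|\cS[F^2]\|,\qquad\sum_a|Q(\partial_aF)Py|^2\le\delta^{-2}\sigma^2|Fy|^2 .
\end{equation}

We now take expectations in \eqref{step1} and \eqref{step2}. We bound $\|\cS[P]\|$ and $\|\cS[F^2]\|$ by Lemma \ref{lem.mass}, and by $\sigma^2$ on the exceptional event. We also use $\E|Py|^2\le\alpha(x)\le1$ and $v^2/\sigma^2=\ell^{-2}$. The result is
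\[
\E\sum_a|(\partial_aF)y|^2\le C\big(\alpha(x)^2+\ell^{-2}\big)+3\cdot\frac{4\sigma^2\mu+\sigma^2\mu}{\delta^2}=C\big(\alpha(x)^2+\ell^{-2}\big)+\frac5{12}\mu .
\]
Insert this into \eqref{step0} and take the supremum over $y$. Since $\frac19+\frac5{12}<1$, we get $\mu\le C(\alpha(x)^2+\ell^{-2})$. \qed

\begin{thebibliography}{99}
\small

\bibitem{ALLPT} R. Adamczak, R. Lata{\l}a, A. Litvak, A. Pajor, N. Tomczak-Jaegermann. Chevet type inequality and norms of submatrices. \emph{Studia Math.} 210 (2012).

\bibitem{ALPT1} R. Adamczak, A. Litvak, A. Pajor, N. Tomczak-Jaegermann. Quantitative estimates of the convergence of the empirical covariance matrix in log-concave ensembles. \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{ALPT2} R. Adamczak, A. Litvak, A. Pajor, N. Tomczak-Jaegermann. Sharp bounds on the rate of convergence of the empirical covariance matrix. \emph{C. R. Math. Acad. Sci. Paris} 349 (2011).

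\bibitem{ABY} R. Aoun, M. Banna, P. Youssef. Matrix Poincar\'e inequalities and concentration. \emph{Adv. Math.} 371 (2020).

\bibitem{BK} K. Balasubramanian, S. Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728.

\bibitem{BBvH} A. Bandeira, M. Boedihardjo, R. van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234 (2023).

\bibitem{BvH} A. Bandeira, R. van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \emph{Ann. Probab.} 44 (2016).

\bibitem{BX} Z. Bao, X. Xu. Extreme eigenvalues of log-concave ensemble. arXiv:2212.11634.

\bibitem{BKL} P. Bizeul, B. Klartag, J. Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474.

\bibitem{Bou} J. Bourgain. Random points in isotropic convex sets. In \emph{Convex Geometric Analysis}, MSRI Publ. 34 (1999).

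\bibitem{BrvH} T. Brailovskaya, R. van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.} 34 (2024).

\bibitem{CT} D. Chafa\"{\i}, K. Tikhomirov. On the convergence of the extremal eigenvalues of empirical covariance matrices with dependence. \emph{Probab. Theory Related Fields} 170 (2018).

\bibitem{CL} G. Chen, X. Lyu. Tracy--Widom law for sample covariance matrices under quadratic form concentration. arXiv:2610.41416.

\bibitem{EL} R. Eldan, J. Lehec. Bounding the norm of a log-concave vector via thin-shell estimates. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116 (2014).

\bibitem{FMPW} Z. Fan, R. Ma, E. Paquette, Z. Wang. Anisotropic local law for non-separable sample covariance matrices. arXiv:2602.17960.

\bibitem{FLM} M. Fernandez, G. Livshyts, S. Mui. On the smallest singular value of log-concave random matrices. Preprint (2025).

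\bibitem{GM} M. Gromov, V. Milman. A topological application of the isoperimetric inequality. \emph{Amer. J. Math.} 105 (1983).

\bibitem{HTh} U. Haagerup, S. Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. \emph{Ann. of Math.} 162 (2005).

\bibitem{HT} D. Huang, J. Tropp. From Poincar\'e inequalities to nonlinear matrix concentration. \emph{Bernoulli} 27 (2021).

\bibitem{KLS} R. Kannan, L. Lov\'asz, M. Simonovits. Random walks and an $O^*(n^5)$ volume algorithm for convex bodies. \emph{Random Structures Algorithms} 11 (1997).

\bibitem{Lat} R. Lata{\l}a. On weak tail domination of random vectors. \emph{Bull. Pol. Acad. Sci. Math.} 57 (2009).

\bibitem{LvHY} R. Lata{\l}a, R. van Handel, P. Youssef. The dimension-free structure of nonhomogeneous random matrices. \emph{Invent. Math.} 214 (2018).

\bibitem{MM} R. Ma, T. Misiakiewicz. The anisotropic local law for sample covariance matrices under quadratic-form concentration. arXiv:2609.09440.

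\bibitem{PP} A. Pajor, L. Pastur. On the limiting empirical measure of eigenvalues of the sum of rank one matrices with log-concave distribution. \emph{Studia Math.} 195 (2009).

\bibitem{PS} L. Pastur, M. Shcherbina. \emph{Eigenvalue Distribution of Large Random Matrices}. Amer. Math. Soc., 2011.

\bibitem{Rud} M. Rudelson. Random vectors in the isotropic position. \emph{J. Funct. Anal.} 164 (1999).

\bibitem{SZ} Song and Zhang. An $O(1)$ bound for the KLS constant. Preprint (2026).

\bibitem{Str} M. Strzelecka. Estimates of norms of log-concave random matrices with dependent entries. \emph{Electron. J. Probab.} 24 (2019).

\end{thebibliography}

\end{document}
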